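\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,graphicx,fullpage,framed,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TVD}{\mathsf{TVD}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\Land}{\mathsf{Land}}
\newcommand{\Ans}{\mathsf{Ans}}
\newcommand{\rej}{\mathsf{rej}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Lifting Attacks Beyond Linear Sketches:\\ White-Box Robustness and Pseudodeterminism Need Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
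\maketitle

\begin{abstract}
We show how to lift adaptive attacks on linear sketches to polynomial-time attacks on \emph{arbitrary} one-pass turnstile streaming algorithms whose memory is visible to the adversary. The main step is a structural theorem: after a random prefix of polynomial length, every $S$-bit algorithm behaves like one fixed linear sketch with at most $S+2$ rows, and the adversary can query this sketch efficiently.

As a consequence, approximating the $L_2$ norm within any polynomial factor takes $\Theta(n\log n)$ bits against a polynomial-time white-box adversary. No cryptographic assumption, and no random oracle, improves on storing the input. We also prove that every pseudodeterministic turnstile algorithm for this problem needs $\Omega(n)$ bits, which resolves a question of Goldwasser, Grossman, Mohanty, and Woodruff (ITCS 2020). Both bounds were previously known only for linear sketches. More generally, we transfer noise-tolerant lower bounds for deterministic linear sketches to both models, with applications to matrix norms, point queries, and compressed sensing. A second attack gives nearly tight bounds for distinct elements, and for every constant-factor approximation of $F_p$, $p\neq1$, on insertion-only streams.
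\end{abstract}

\section{Introduction}
In the \emph{streaming model}, an algorithm makes one pass over a long sequence of updates to a vector $x\in\Z^n$. It must approximate a statistic of $x$ in far less space than it takes to write $x$ down. In a \emph{turnstile} stream, updates may both increase and decrease coordinates. The classical algorithms for such streams are linear sketches: they draw a random matrix $\bA$ with few rows and maintain $\bA x$~\cite{AMS99,CCF04}.

The analysis of a linear sketch assumes that the stream is independent of $\bA$, and this assumption is necessary. Hardt and Woodruff~\cite{HW13} gave an adaptive attack on real-valued sketches for the $L_2$ norm. Gribelyuk, Lin, Woodruff, Yu, and Zhou~\cite{GLW25} lifted it to integer sketches and integer queries, so that it can be carried out in a stream. Their attack runs in polynomial time and rules out every polynomial approximation factor. Related attacks apply to linear and union-composable sketches for distinct elements~\cite{GLW24,CNS24}.

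All of these attacks assume that the algorithm has a special form. For general algorithms the picture changed in 2026: in the adversarially robust model of~\cite{BJWY22}, non-linear algorithms approximate $F_p$ for $p\in[0,2]$ in polylogarithmic space~\cite{GLW26a,GLW26b,GLL26}. These algorithms keep their random bits secret, and their answers depend on those bits. Two well-studied guarantees ask whether this can be avoided.

The first is robustness against a \emph{white-box} adversary, who sees the memory and the past coins of the algorithm~\cite{ABJ22}. If this adversary has unlimited time, then estimating $F_p$ for $p\ne1$ takes $\Omega(n)$ bits~\cite{ABJ22}. If it runs in polynomial time, then cryptography can keep it from finding bad streams. Under lattice assumptions, one can recover sparse vectors and low-rank matrices, and detect inputs that are not of this form, in nearly the space needed for the output~\cite{FW23,FJW24}. For norm estimation, to our knowledge, neither a sublinear-space algorithm nor an efficient attack on general algorithms was known.
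\begin{quote}
\emph{Can cryptography give sublinear-space norm estimation against a polynomial-time adversary who sees the memory of the algorithm?}
\end{quote}

The second guarantee is \emph{pseudodeterminism}: on each stream, the algorithm returns one canonical correct answer with probability at least $\frac23$. Goldwasser, Grossman, Mohanty, and Woodruff~\cite{GGMW20} proved that pseudodeterministic real-valued linear sketches for the $L_2$ norm need $\Omega(n)$ rows, and left the streaming problem open. The attack of~\cite{GLW25} extends their bound to integer sketches. For general algorithms, approximate counting needs $\Omega(\log n)$ bits~\cite{GGS23}; see also~\cite{BKKS23}. The recent communication lower bounds of~\cite{GHR26,Wat26} give $n^{c}$ bits, for a small constant $c$, once their gadgets are embedded in a stream.
\begin{quote}
\emph{Is there a pseudodeterministic streaming algorithm for the $L_2$ norm with sublinear space?}
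\end{quote}

Turnstile algorithms can be simulated by linear sketches~\cite{LNW14}, even on streams of polynomial length~\cite{JLY26}. However, these simulations are not efficient, and the sketch they produce need not be pseudodeterministic. They therefore do not answer either question; we explain the obstacle in Section~\ref{sec:overview}.

\subsection{Our Contributions: Lifting Framework and Applications}
We answer both questions in the negative. Our main tool makes an arbitrary algorithm act as a single linear sketch, using only streams that are easy to sample.

\begin{theorem}[Informal, see Theorems~\ref{thm:exact} and~\ref{thm:smooth}]\label{thm:informal}
For every space bound $S$, there is a random stream prefix of polynomial length, and a polynomial-time randomized procedure that extends it to a stream with any given polynomially-bounded frequency vector, with the following property. Run any $S$-bit algorithm on the prefix. With high probability, there is then one integer matrix $\bA$ with at most $S+2$ rows and polynomially-bounded entries such that, for all $x,x'$ with $\bA x=\bA x'$, the answers on the extensions to $x$ and to $x'$ are within total variation distance $\frac1{\poly(n)}$. If the frequency vectors are scaled and slightly perturbed, then $\frac{S+1}{\log n}$ real rows suffice.
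\end{theorem}

Theorem~\ref{thm:informal} makes no assumption about the problem being solved. It turns black-box attacks on linear sketches into white-box attacks on all algorithms (Corollary~\ref{cor:transfer}). We combine it with a short procedure for learning the hidden sketch to obtain our main result.

\begin{theorem}\label{thm:main}
Let $n\ge3$, $B\ge1$, and $\gamma\in(0,\frac12)$.
\begin{enumerate}
\item There is a white-box adversary, running in time $\poly(n,B,1/\gamma)$, against which every turnstile algorithm with at most $(n-1)\log n$ bits fails to output a $B$-approximation to $\|x\|_2$ with probability at least $\frac12-\gamma$.
\item Every pseudodeterministic turnstile algorithm that outputs a $B$-approximation to $\|x\|_2$ on streams of length $\poly(n,B)$ uses $\Omega(n)$ bits.
\end{enumerate}
\end{theorem}

The first bound is optimal up to a constant factor, since for $B=\poly(n)$ the whole vector fits in $O(n\log n)$ bits. It holds even if the algorithm has a random oracle and draws fresh coins at every step. The adversary never inspects the bits of the memory. It only runs copies of the algorithm from the current state.

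The same proof applies to many problems. Suppose that every \emph{known} matrix with $r$ rows confuses two inputs that need different answers, even after small perturbations. We show that pseudodeterministic algorithms then need $\Omega(r)$ bits. If such inputs can be computed from the matrix in polynomial time, then white-box algorithms need $\Omega(r\log n)$ bits (Theorem~\ref{thm:attack} and Corollary~\ref{cor:pd}). In this sense, \emph{pseudodeterministic turnstile algorithms for noise-tolerant problems are no stronger than deterministic linear sketches}. Table~\ref{tab:results} lists the consequences.

\begin{table}[htb]
\centering
\resizebox{\columnwidth}{!}{
\begin{tabular}{l|c|c|c}
Problem & White-box UB & Our white-box LB & Our pseudodeterministic LB\\\hline
$L_p$ norm, $p>0$, factor $\poly(n)$ & $O(n\log n)$ & $\Omega(n\log n)$ & $\Omega(n)$\\
Operator and Ky Fan norms, $d\times d$ & $O(d^2\log d)$ & $\Omega(d^2\log d)$ & $\Omega(d^2)$\\
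$L_1$ point query, $\eps\ge n^{-1/2}$ & $O(\eps^{-2}\log^2n)$~\cite{NNW14} & $\Omega(\eps^{-2}\log n)$ & $\Omega(\eps^{-2})$\\
$L_2$ point query, $\ell_2/\ell_2$ recovery & $O(n\log n)$ & $\Omega(n\log n)$ & $\Omega(n)$\\
$L_0$, factor $\alpha\le n^{0.99}$ & $\tilde O(n/\alpha)$~\cite{FW23} & $\Omega(n/\alpha)$ & $\Omega(n/(\alpha\log n))$\\
Insertion-only $F_p$, $p\ne1$, factor $O(1)$ & $O(n\log n)$ & $\Omega(n)$ & $\Omega(n/\log n)$
\end{tabular}}
\caption{Space in bits for one pass over a stream of polynomial length. The white-box lower bounds use polynomial-time adversaries. Upper bounds without a citation store the input. The bound of~\cite{FW23} uses a lattice assumption and a random oracle.}
\label{tab:results}
\end{table}

\subsection{Our Contributions: Distinct Elements and Insertion-Only Streams}
The attack behind Theorem~\ref{thm:main} uses deletions, and it perturbs every coordinate. It therefore says nothing about insertion-only streams, or about the number $L_0$ of nonzero coordinates. We handle both with a second attack, which needs only $n$ updates. Write $F_p=\sum_i|x_i|^p$ and $F_0=L_0$.

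\begin{theorem}\label{thm:short}
There is a constant $c>0$, and for each $p\ge0$ with $p\neq1$ a constant $C_p$, such that the following holds for all $\alpha\ge2$. A white-box adversary running in time $\poly(n)$, using a stream of length at most $n$, makes any $S$-bit algorithm fail with probability at least $0.48$ to output an $\alpha$-approximation to
\begin{enumerate}
\item $L_0$ on turnstile streams, if $S\le cn/\alpha$;
\item $F_p$ on insertion-only streams, if $S\le n/\alpha^{C_p}$.
\end{enumerate}
The same space bounds hold for pseudodeterministic algorithms, up to a factor of $O(\log n)$ and an additive constant.
\end{theorem}

The first item shows that the trade-off between space and approximation achieved by lattice-based sparse recovery~\cite{FW23} is optimal up to polylogarithmic factors. All of our results concern one pass. We do not know whether the pseudodeterministic bounds hold for two passes, or whether they can be raised by a factor of $\log n$.

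\subsection{Technical Overview}\label{sec:overview}
The standard way to expose linear structure in a turnstile algorithm is to feed it random vectors $X_1,\ldots,X_k$ and then the vector $x-Z$, where $Z=\sum_jX_j$~\cite{LNW14,HLY19,JLY26}. Jiang, Liu, and Yu~\cite{JLY26} fix the sequence of memory states along this stream. Conditioned on these states, $Z$ is nearly invariant under a large set of translations, which forms the kernel of the sketch. An efficient adversary cannot perform this conditioning. If the state contains a collision-resistant hash of the history, it cannot find even two streams with the same states. Without the conditioning, each query may meet a different sketch, and there is nothing to learn.

\paragraph{Freezing the sketch.}
We show that it suffices to fix a \emph{prefix} $X_1,\ldots,X_J$. The answer on any target $x$ is determined by $Z$ and the state $H_k$ after $X_k$, together with fresh coins. The pair $(H_k,Z)$ has entropy $S+O(n\log k)$, which is much smaller than $k$. Hence for a random $J$, revealing $X_{J+1}$ and the next state barely changes its conditional law $\Lambda$. This is the chain-rule argument used in correlation rounding~\cite{RT12}.

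Now suppose that two typical values $a,a'$ of $X_{J+1}$ lead to the same state. The two resulting laws are both close to $\Lambda$, and they are exact translates of one another by $a-a'$. So $a-a'$ is an almost-period of $\Lambda$ itself, much as in the argument of Croot and Sisask~\cite{CS10}. The collision appears only in the analysis, and the adversary never has to find it.

\paragraph{From almost-periods to a matrix.}
The almost-periods contain the difference set of a set of density $2^{-S-1}$. We extract an integer sketch from this set using dissociated Fourier frequencies, following~\cite{Cha02,HLY19,JLY26}. When noise is allowed, a volume argument gives a real sketch with a factor of $\log n$ fewer rows.

\paragraph{Learning the sketch.}
As in~\cite{HW13,GLW25}, the adversary learns the rowspan over many rounds. It guesses a subspace and picks two conflicting inputs that the guess cannot distinguish. If the algorithm cannot distinguish them either, the adversary wins. Otherwise, the average gradient of the acceptance probability between the two inputs is a new direction that nearly lies in the rowspan. A determinant bounds the number of rounds.

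\paragraph{An attack without deletions.}
For Theorem~\ref{thm:short}, we insert a few sets, each obtained from the previous one by a random walk. If the walks are short, the algorithm must report a small union. We want to run long walks and keep that report. To do so, we reject steps by the Metropolis rule, with a potential proportional to the probability that the algorithm will report a small union.

The danger is that the algorithm traps the walk, so that most steps are rejected. We prevent this by smoothing the potential with noise, and removing the noise gradually as the walk proceeds. Every rejection then costs free energy, and an $S$-bit state supplies only $O(S)$ of it.

\section{Preliminaries}\label{sec:prelim}
We write $\log$ for the binary logarithm, and measure entropy and the divergence $\KL$ in nats. An $\alpha$-approximation to $F$ is a number in $[F,\alpha F]$. We write $P_V$ for the orthogonal projection onto a subspace $V$. We use Pinsker's inequality $\TVD(P,Q)\le\sqrt{\KL(P\|Q)/2}$, and the standard bounds
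\begin{equation}\label{eq:hellinger}
\mathsf{h}^2\le\TVD(P,Q)\le\sqrt{2\mathsf{h}^2},\qquad\text{where }\mathsf{h}^2=1-\sum_z\sqrt{P(z)Q(z)}.
\end{equation}

\subsection{Algorithms and Adversaries}
A stream consists of unit updates $x_i\leftarrow x_i\pm1$. To \emph{feed} a vector $y\in\Z^n$ means to send the $\|y\|_1$ updates that add $y$, in order of coordinates. A \emph{problem} specifies a set of correct answers for each $x\in\Z^n$.

\begin{definition}[Algorithm]
For an integer $S\ge1$, an \emph{$S$-bit algorithm} has a key, drawn before the stream begins, and a state in $\{0,1\}^S$. An update map takes a state and an update to a new state. An answer map takes a state to an answer. Both maps may depend arbitrarily on the key and on fresh coins.
\end{definition}

The key is not charged to the space, and it may contain a random oracle. A step counter, if one is needed, is part of the state. Our attacks succeed for every key and every initial state, so we regard both as fixed.

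\begin{definition}[Copying adversary]
A \emph{copying adversary} chooses the stream. It may also copy the current state, send updates to a copy, and read the answer of a copy. Copies use the same key and independent coins. The adversary \emph{wins} if the answer of the original algorithm at the end of the stream is incorrect. Each call to the algorithm counts as one step of its running time.
\end{definition}

A white-box adversary knows the key and the state, so it can simulate a copying adversary. We describe the attacks using real arithmetic. All estimates have inverse-polynomial slack, so logarithmically many bits of precision suffice.

\subsection{From Attacks to Pseudodeterministic Lower Bounds}
The canonical answer of a pseudodeterministic algorithm may depend on the whole stream, and not only on its frequency vector. The following reduction is essentially the one used for sketches in~\cite{GGMW20}.

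\begin{lemma}\label{lem:pd}
Suppose a copying adversary wins against every $S_0$-bit algorithm with probability at least $\frac13$. Suppose it reads at most $N$ answers including the last, where $N\ge2$, all on streams of length at most $m$. Then the space $S$ of any pseudodeterministic algorithm for streams of length at most $m$ satisfies $O(S\log N)+\lceil\log(m+1)\rceil>S_0$.
\end{lemma}
\begin{proof}
Run $O(\log N)$ independent instances and return the most frequent answer. On each fixed stream, this answer is canonical except with probability $\frac1{10N}$. Place the coins for all time steps in the key, and add a step counter to the state. The result has $O(S\log N)+\lceil\log(m+1)\rceil$ bits.

Fix the coins of the adversary, and consider the streams whose answers it would read if every answer were canonical. These at most $N$ streams do not depend on the key. With probability at least $\frac9{10}$, they all receive canonical answers. In that case the real interaction follows exactly these streams and the adversary loses. So the new algorithm has more than $S_0$ bits.
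\end{proof}

\section{Lifting Framework}\label{sec:lifting}
Let $\mu$ be a distribution on $\{0,\ldots,q-1\}^n$ and let $k$ be a positive integer. We use two procedures.
\begin{itemize}
\item \emph{The prefix.} Draw $J$ uniformly from $\{0,\ldots,k-1\}$, and feed independent vectors $X_1,\ldots,X_J\sim\mu$.
\item $\Land(x)$, for $x\in\Z^n$. Starting from the state reached after the prefix, feed fresh independent vectors $X_{J+1},\ldots,X_k\sim\mu$. Then feed $x-Z$, where $Z=X_1+\cdots+X_k$, and read the answer.
\end{itemize}
The resulting stream has frequency vector $x$ and length at most $2knq+\|x\|_1$. A copying adversary can run $\Land$ many times from the same prefix.

Let $H_j$ be the state after $X_j$. An \emph{outcome} of the prefix is a value of $(J,X_1,H_1,\ldots,X_J,H_J)$. Given an outcome, let $\Ans(x)$ be the law of the answer of $\Land(x)$, and let $\Lambda$ be the law of $(H_k,Z)$. For $w\in\Z^n$, let $\rho(w)$ be the total variation distance between $\Lambda$ and the law of $(H_k,Z+w)$. The answer of $\Land(x)$ is a randomized function of $(H_k,x-Z)$. Together with the triangle inequality, this gives
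\begin{equation}\label{eq:rho}
\TVD(\Ans(x),\Ans(x+w))\le\rho(w),\qquad\rho(-w)=\rho(w),\qquad\rho(w+w')\le\rho(w)+\rho(w').
\end{equation}

\subsection{A Random Prefix Creates Almost-Periods}
\begin{lemma}[Freezing lemma]\label{lem:freeze}
Let $\eps,\tau\in(0,1)$. There is $k=\poly(n,S,\log q,1/\eps,1/\tau)$ such that for every $S$-bit algorithm, with probability at least $1-\eps$ over the outcome of the prefix, there is a set $G\subseteq\{0,\ldots,q-1\}^n$ with
\[\mu(G)\ge2^{-S-1}\qquad\text{and}\qquad\rho(a-a')\le2\tau\quad\text{for all }a,a'\in G.\]
\end{lemma}
\begin{proof}
Choose $k$ so that $k\ge2E/(\eps\tau)^2$, where $E=S+n\ln(kq)$ bounds the entropy of $(H_k,Z)$. Let $\mathcal F_j=(X_1,H_1,\ldots,X_j,H_j)$, and let $\Lambda_j$ be the law of $(H_k,Z)$ given $\mathcal F_j$. Thus $\Lambda=\Lambda_J$. By the chain rule,
\[\sum_{j=0}^{k-1}\E\,\KL(\Lambda_{j+1}\|\Lambda_j)=\sum_{j=0}^{k-1}I(H_k,Z\,;\,X_{j+1},H_{j+1}\mid\mathcal F_j)\le E.\]
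Pinsker's and Jensen's inequalities give $\E\,\TVD(\Lambda_{J+1},\Lambda_J)\le\sqrt{E/(2k)}\le\eps\tau/2$. By Markov's inequality, with probability at least $1-\eps$ the outcome satisfies
\[\E[\TVD(\Lambda_{J+1},\Lambda)\mid J,\mathcal F_J]\le\tau/2.\]

Fix such an outcome. For a value $(a,h)$ of $(X_{J+1},H_{J+1})$ with positive probability, let $\Lambda^{a,h}$ be the corresponding value of $\Lambda_{J+1}$. Call $(a,h)$ \emph{good} if $\TVD(\Lambda^{a,h},\Lambda)\le\tau$. Good pairs have total probability at least $\frac12$. So for some state $h$, the good pairs with second entry $h$ have probability at least $2^{-S-1}$. Let $G=\{a:(a,h)\text{ is good}\}$. Then $\mu(G)\ge2^{-S-1}$.

Given $H_{J+1}=h$, the pair $(H_k,X_{J+2}+\cdots+X_k)$ is independent of $X_{J+1}$. Hence for $a,a'\in G$, the law $\Lambda^{a,h}$ is the translate of $\Lambda^{a',h}$ by $a-a'$ in the second component. Both laws are within $\tau$ of $\Lambda$, so $\rho(a-a')\le2\tau$.
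\end{proof}

\subsection{Exact Lifting}
We first extract a sketch that describes the algorithm on every bounded integer vector.

\begin{theorem}[Exact lifting]\label{thm:exact}
Let $D\ge1$, $\eps\in(0,1)$, and $M=\lceil20(S+3)nD/\eps\rceil$. There are $q,k=\poly(n,S,D,1/\eps)$ and an efficiently samplable $\mu$ such that the following holds for every $S$-bit algorithm. With probability at least $1-\eps$ over the outcome of the prefix, there is a matrix $\bA\in\{0,\ldots,M-1\}^{r\times n}$ with $r\le S+2$ such that
\[\TVD(\Ans(x),\Ans(x'))\le\eps\qquad\text{for all }x,x'\in\Z^n\cap[-D,D]^n\text{ with }\bA x=\bA x'.\]
\end{theorem}
\begin{proof}
Set $t=S+3$, $\delta=\eps/(20tnD)$, $q=1+\lceil t/\delta^2\rceil$, and $\tau=\eps^2/(64t^2)$. Let $\mu$ have independent $\mathrm{Binomial}(q-1,\frac12)$ coordinates. Take $k$ and $G$ from Lemma~\ref{lem:freeze}, and let $\nu$ be $\mu$ conditioned on $G$.

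We work on the torus $(\R/\Z)^n$, where $\|\xi\|$ denotes the $L_\infty$ distance from $\xi$ to $0$. Write $e(z)=e^{2\pi iz}$ and $\hat f(\xi)=\sum_zf(z)e(\ip\xi z)$. For independent $a,a'\sim\nu$, define $|\xi|_\nu\ge0$ by
\[|\xi|_\nu^2=1-|\hat\nu(\xi)|^2=\E\left[1-\cos2\pi\ip\xi{a-a'}\right]=\tfrac12\,\E\left|1-e(\ip\xi{a-a'})\right|^2.\]
The last expression shows that $|\xi+\xi'|_\nu\le|\xi|_\nu+|\xi'|_\nu$. Let $\Gamma=\{\xi:|\xi|_\nu\le\frac1{2t}\}$.

\emph{Step 1: the spectrum of $\Lambda$ lies mostly in $\Gamma$.}
Let $\psi_h(z)=\sqrt{\Lambda(h,z)}$. By Parseval's identity, $\sigma(\xi)=\sum_h|\hat\psi_h(\xi)|^2$ is a probability density on the torus, and
\[\mathsf h^2(w):=1-\sum_{h,z}\psi_h(z)\psi_h(z+w)=\E_{\xi\sim\sigma}\left[1-\cos2\pi\ip\xi w\right].\]
By~\eqref{eq:hellinger}, we have $\mathsf h^2(w)\le\rho(w)\le\sqrt{2\mathsf h^2(w)}$. Averaging over $w=a-a'$ gives $\E_{\xi\sim\sigma}|\xi|_\nu^2\le2\tau$. Hence $\Pr_{\xi\sim\sigma}[\xi\notin\Gamma]\le8t^2\tau=\eps^2/8$.

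\emph{Step 2: $\Gamma$ has few generators.}
Let $\Xi$ be a finite set of points with $|\xi|_\nu\le\frac12$ and pairwise distances at least $\delta$. We claim that $|\Xi|\le2^{S+2}$. If $\|\xi\|\ge\delta$, then
\[|\hat\mu(\xi)|=\prod_i|\cos\pi\xi_i|^{q-1}\le e^{-(q-1)\delta^2}\le2^{-S-3}.\]
Choose unit complex numbers $c_\xi$ with $c_\xi\hat\nu(\xi)=|\hat\nu(\xi)|$. Since $\nu\le2^{S+1}\mu$ pointwise,
\[\tfrac34|\Xi|^2\le\Big(\sum_{\xi\in\Xi}|\hat\nu(\xi)|\Big)^2\le2^{S+1}\,\E_{a\sim\mu}\Big|\sum_{\xi\in\Xi}c_\xi e(\ip\xi a)\Big|^2\le2^{S+1}|\Xi|+\tfrac14|\Xi|^2.\]
This proves the claim.

Call a family of points \emph{dissociated} if its subset sums are pairwise at distance at least $\delta$. A dissociated family of $t$ points of $\Gamma$ would have $2^{S+3}$ subset sums, each with $|\cdot|_\nu\le\frac12$, contradicting the claim. So a maximal dissociated family $\xi_1,\ldots,\xi_r$ in $\Gamma$ has $r\le S+2$. By maximality, each $\xi\in\Gamma$ is within $\delta$ of a sum $\sum_jc_j\xi_j$ with $c_j\in\{-1,0,1\}$.

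\emph{Step 3: the sketch.}
Represent $\xi_j$ in $[0,1)^n$, and let the $j$-th row of $\bA$ be $\bA_j=\lfloor M\xi_j\rfloor$. Since $M\ge1/\delta$, each $\xi\in\Gamma$ is within $(r+1)\delta\le t\delta$ of a sum $\sum_jc_j\bA_j/M$. Let $w=x-x'$, so that $\bA w=0$ and $\|w\|_1\le2nD$. For every $\xi\in\Gamma$, the number $\ip\xi w$ is then within $2nDt\delta=\eps/10$ of an integer. By Step 1,
\[\mathsf h^2(w)\le2\pi^2(\eps/10)^2+2\cdot\eps^2/8\le\eps^2/2.\]
Thus $\rho(w)\le\eps$, and the theorem follows from~\eqref{eq:rho}.
\end{proof}

\begin{corollary}[Lifting attacks]\label{cor:transfer}
Fix any problem, and let $D,\eps,M$ be as above. Suppose an attack makes $N$ adaptive queries in $\Z^n\cap[-D,D]^n$ to an oracle that returns a freshly randomized function of $\bA x$. Suppose that its last query is answered incorrectly with probability at least $p$, for every such function and every integer matrix $\bA$ with at most $S+2$ rows and entries bounded by $M$. Then a copying adversary wins against every $S$-bit algorithm with probability at least $p-(N+1)\eps$, using additional time $\poly(n,S,D,1/\eps)$ per query.
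\end{corollary}
\begin{proof}
Feed the prefix. Answer each query by running $\Land$ on a copy, except that the last query is run on the original. Suppose the conclusion of Theorem~\ref{thm:exact} holds. Consider the oracle that, given $\bA x$, takes a fixed $x'\in\Z^n\cap[-D,D]^n$ with $\bA x'=\bA x$ and samples from $\Ans(x')$. Each real answer is within total variation distance $\eps$ of the answer of this oracle, so the two interactions are within $N\eps$.
\end{proof}

\subsection{Smoothed Lifting}
To obtain optimal bounds we need a sketch with fewer rows. The next lemma shows that the differences of a dense subset of a box span a large subspace with small coefficients.

\begin{lemma}\label{lem:volume}
Let $q\ge2$, and let $G\subseteq\{0,\ldots,q-1\}^n$ satisfy $|G|\ge2^{-S-1}q^n$. There are a subspace $W\subseteq\R^n$ with $\dim W\le\frac{S+1}{\log q}$ and a matrix $\bB$ with at most $n$ columns, all in $G-G$, such that every $w\perp W$ can be written as $w=\bB c$ with $\|c\|_1\le3n^{3/2}\|w\|_2$.
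\end{lemma}
\begin{proof}
Among the bases of $\operatorname{span}(G-G)$ contained in $G-G$, let $\bB$ be one of maximum volume. By Cramer's rule, every $y\in G-G$ equals $\bB c$ for some $c$ with $\|c\|_\infty\le1$. Let $U$ be the span of the left singular vectors of $\bB$ whose singular values are at least $\frac1{3n}$, and let $W=U^\perp$. Every $w\in U$ equals $\bB c$ with $\|c\|_2\le3n\|w\|_2$, which gives the bound on $\|c\|_1$. Moreover, every $y\in G-G$ satisfies
\[\|P_Wy\|_1\le\sqrt n\,\|P_Wy\|_2\le\sqrt n\cdot\tfrac1{3n}\cdot\sqrt n=\tfrac13.\]

It remains to bound $u=\dim U$ from below. Take an $n\times u$ basis matrix for $U$, and a set $I$ of $u$ rows with the largest absolute determinant. By Cramer's rule again, $\|w\|_\infty\le\|w_I\|_1$ for all $w\in U$. Suppose that $y\in G-G$ vanishes on $I$. Then $(P_Uy)_I=-(P_Wy)_I$, so $\|P_Uy\|_\infty\le\frac13$ and $\|y\|_\infty\le\frac23$. Since $y$ is integral, $y=0$. Thus the points of $G$ are determined by their coordinates in $I$. It follows that $q^u\ge|G|\ge2^{-S-1}q^n$.
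\end{proof}

For an integer scale $L\ge1$ and $v\in\R^n$, let $\Land_L(v)$ be the procedure $\Land(\lfloor Lv\rfloor+\eta)$, where $\eta$ is uniform in $\{0,\ldots,L-1\}^n$. Let $\Ans_L(v)$ be the law of its answer. Its final frequency vector $x$ always satisfies $\|x/L-v\|_\infty\le1$.

\begin{theorem}[Smoothed lifting]\label{thm:smooth}
Let $q\ge2$, $\eps\in(0,1)$, and $L=\lceil2n^2q/\eps\rceil$. Let $\mu$ be uniform on $\{0,\ldots,q-1\}^n$. There is $k=\poly(n,S,q,1/\eps)$ such that the following holds for every $S$-bit algorithm. With probability at least $1-\eps$ over the outcome of the prefix, there is a subspace $W$ with $\dim W\le\frac{S+1}{\log q}$ such that
\[\TVD(\Ans_L(v),\Ans_L(v+w))\le\eps\qquad\text{for all }v\in\R^n\text{ and all }w\perp W\text{ with }\|w\|_2\le2.\]
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:freeze} with $\tau=\eps/(24n^{3/2}L)$, and then Lemma~\ref{lem:volume}. Write $Lw=\bB c$ with $\|c\|_1\le6n^{3/2}L$. Round the entries of $c$ toward zero to get $\bar c$, and let $\bar w=\bB\bar c\in\Z^n$. By~\eqref{eq:rho}, we have $\rho(\bar w)\le2\tau\|\bar c\|_1\le\eps/2$. So landing at $\lfloor Lv\rfloor+\eta$ and at $\lfloor Lv\rfloor+\bar w+\eta$ gives answers within distance $\eps/2$.

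Next, $\|Lw-\bar w\|_\infty\le n(q-1)$. Hence the integer vector $y=\lfloor L(v+w)\rfloor-\lfloor Lv\rfloor-\bar w$ has $\|y\|_1\le n^2q$. The laws of $\eta$ and $\eta+y$ are within distance $\|y\|_1/L\le\eps/2$. The triangle inequality completes the proof.
\end{proof}

\section{Attacking Arbitrary Turnstile Algorithms}\label{sec:attack}
In this section, we show that if a problem defeats every known matrix with $r$ rows, then it defeats every algorithm with $r\log q$ bits. Throughout, $n\ge2$, $0\le r<n$, and $R\ge1$.

\begin{definition}[Conflict]\label{def:conflict}
A \emph{conflict} for a problem consists of two vectors $v_0,v_1\in\R^n$ and, for each integer $L\ge1$, a test $\phi_L$ from answers to $\{0,1\}$, with the following property. If $j\in\{0,1\}$ and $x\in\Z^n$ satisfies $\|x/L-v_j\|_\infty\le2$, then $\phi_L$ maps every correct answer for $x$ to $j$.

The problem is \emph{$(r,R)$-hard} if for every $r$-dimensional subspace $V$ there is a conflict with $v_1-v_0\perp V$ and $\|v_0\|_2,\|v_1\|_2\le R$.
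\end{definition}

\begin{theorem}\label{thm:attack}
Let a problem be $(r,R)$-hard, let $q\ge3$ be an integer, and let $\gamma\in(0,\frac12)$. There is a copying adversary that wins with probability at least $\frac12-\gamma$ against every algorithm with $S\le r\log q$ bits. It takes $\poly(n,q,R,1/\gamma)$ steps, where finding a conflict for a given subspace and evaluating a test each count as one step.
\end{theorem}

\subsection{Algorithm for the Attack}
The attack is given in Figure~\ref{fig:attack}. Since $q\ge3$, we have $(S+1)/\log q<r+1$. So the subspace $W$ of Theorem~\ref{thm:smooth} has dimension at most $r$.

\begin{figure}[htb]
\begin{framed}
\textbf{Parameters:} $T=\lceil Cn\log(nR/\gamma)\rceil$ for a large constant $C$, \ $\beta=\frac{\gamma}{8R\sqrt T}$, \ $\eps=\frac\beta n$, \ $m=\big\lceil\frac{16Tn^2}{\gamma\beta^2}\big\rceil$. Take $\mu,k,L$ from Theorem~\ref{thm:smooth}.

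\smallskip
\textbf{Attack:} Feed the prefix, and set $\bC_1=T\beta^2I_n$. For $t=1,\ldots,T$:
\begin{enumerate}
\item Let $V_t$ be the span of the top $r$ eigenvectors of $\bC_t$. Find a conflict $(v_0,v_1,\phi_L)$ for $V_t$ as in Definition~\ref{def:conflict}, and let $u_t=v_1-v_0$.
\item Repeat $m$ times: draw $s$ uniformly from $[0,1]$ and $\theta$ uniformly from the unit sphere, run $\Land_L(v_0+su_t+\theta)$ on a copy, and record the vector $n\,\phi_L(\text{answer})\,\theta$. Let $\hat g_t$ be the average of these vectors.
\item If $|\ip{\hat g_t}{u_t}|\le\gamma/2$, draw $j$ uniformly from $\{0,1\}$ and $\zeta$ uniformly from the unit ball. Run $\Land_L(v_j+\zeta)$ on the original algorithm and \textbf{stop}.
\item Otherwise, set $\bC_{t+1}=\bC_t+\hat g_t\hat g_t^\top$.
\end{enumerate}
\end{framed}
\caption{The attack on an arbitrary turnstile algorithm.}
\label{fig:attack}
\end{figure}

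\subsection{Progress Lemma}
Fix an outcome of the prefix for which the conclusion of Theorem~\ref{thm:smooth} holds. In round $t$, let $f_t(v)$ be the probability that the current test returns $1$ on an answer drawn from $\Ans_L(v)$. Let $\bar f_t(v)=\E_\zeta f_t(v+\zeta)$. Given the earlier rounds, the expectation of $\hat g_t$ is
\[g_t=n\,\E_{s,\theta}\left[f_t(v_0+su_t+\theta)\,\theta\right].\]
We first show that $g_t$ measures how well the algorithm separates $v_0$ from $v_1$, and that it nearly lies in $W$.

\begin{lemma}\label{lem:gradient}
We have $\ip{g_t}{u_t}=\bar f_t(v_1)-\bar f_t(v_0)$ and $\|P_{W^\perp}g_t\|_2\le\beta/2$.
\end{lemma}
\begin{proof}
For a smooth function $f$, the divergence theorem gives $\nabla\,\E_\zeta f(v+\zeta)=n\,\E_\theta[f(v+\theta)\theta]$, as in~\cite{FKM05}. Integrating from $v_0$ to $v_1$ gives the first identity for smooth functions. The function $f_t$ is bounded and constant on the cells of a grid, and the cell boundaries meet each sphere in a set of measure zero. So the identity extends to $f_t$ by mollification and dominated convergence.

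Let $z\perp W$ be a unit vector. The reflection $\theta'=\theta-2\ip\theta zz$ has the same law as $\theta$, and $\ip{\theta'}z=-\ip\theta z$. Therefore
\[\ip{g_t}z=\frac n2\,\E\left[\ip\theta z\big(f_t(v_0+su_t+\theta)-f_t(v_0+su_t+\theta')\big)\right].\]
The vector $\theta-\theta'$ is orthogonal to $W$ and has norm at most $2$. By Theorem~\ref{thm:smooth}, $|\ip{g_t}z|\le n\eps/2=\beta/2$.
\end{proof}

Let $\mathcal E$ be the event that $\|\hat g_t-g_t\|_2\le\beta/2$ in every round. Each recorded vector has norm at most $n$, so $\E\|\hat g_t-g_t\|_2^2\le n^2/m$. Markov's inequality and a union bound give $\Pr[\mathcal E]\ge1-\gamma/4$.

\begin{lemma}[Progress lemma]\label{lem:progress}
Suppose that $\mathcal E$ holds. If the attack does not stop in round $t$, then $\det\bC_{t+1}\ge2\det\bC_t$. Consequently, the attack stops within $T$ rounds.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:gradient}, each $\hat g_i$ satisfies $\|P_{W^\perp}\hat g_i\|_2\le\beta$. So $z^\top\bC_tz\le2T\beta^2$ for all unit vectors $z\perp W$. Since $\dim W\le r$, the min-max theorem shows that the $(r+1)$-st largest eigenvalue of $\bC_t$ is at most $2T\beta^2$. We have $u_t\perp V_t$ and $\|u_t\|_2\le2R$, so
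\[u_t^\top\bC_tu_t\le8T\beta^2R^2=\gamma^2/8.\]
If the attack does not stop, the Cauchy--Schwarz inequality gives
\[\gamma^2/4<\ip{\hat g_t}{u_t}^2\le(\hat g_t^\top\bC_t^{-1}\hat g_t)\,(u_t^\top\bC_tu_t).\]
Hence $\det\bC_{t+1}=(1+\hat g_t^\top\bC_t^{-1}\hat g_t)\det\bC_t\ge2\det\bC_t$. This step has a factor of two to spare, so approximate eigenvectors suffice.

If the attack never stopped, every eigenvalue of $\bC_{T+1}$ would be at most $T\beta^2+Tn^2$. We would get
\[2^T\le(1+n^2/\beta^2)^n=(1+64n^2R^2T/\gamma^2)^n,\]
which is false when the constant $C$ is large.
\end{proof}

\subsection{Putting It All Together}
\begin{proof}[Proof of Theorem~\ref{thm:attack}]
With probability at least $1-\eps-\gamma/4\ge1-\gamma/2$, the conclusion of Theorem~\ref{thm:smooth} and the event $\mathcal E$ both hold. By Lemma~\ref{lem:progress}, the attack then stops in some round $t$. By Lemma~\ref{lem:gradient},
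\[|\bar f_t(v_1)-\bar f_t(v_0)|\le|\ip{\hat g_t}{u_t}|+\tfrac\beta2\cdot2R\le\gamma.\]
The final frequency vector satisfies $\|x/L-v_j\|_\infty\le2$, so the answer is incorrect whenever the test does not return $j$. The final run uses fresh randomness. This event therefore has probability $\frac12(\bar f_t(v_0)+1-\bar f_t(v_1))\ge\frac{1-\gamma}2$, and the adversary wins with probability at least $\frac12-\gamma$. All of $T,m,k,L$ are $\poly(n,q,R,1/\gamma)$, which bounds the running time and the stream length.
\end{proof}

If the algorithm must be correct at several times, the adversary can return the vector to zero and repeat the attack from the new state. With $\gamma=\frac16$ and $O(\log\frac1\delta)$ repetitions, some answer is incorrect with probability at least $1-\delta$.

\begin{corollary}\label{cor:pd}
Suppose that a problem has a pseudodeterministic turnstile algorithm with $S\ge1$ bits for streams of length at most $(nR)^{C'}$, where $C'$ is a sufficiently large absolute constant. Then there is a single real matrix $\bA$ with $O(S)$ rows such that $\bA v_0\ne\bA v_1$ for every conflict with $\|v_0\|_2,\|v_1\|_2\le R$. In particular, if the problem is $(r,R)$-hard, then $S=\Omega(r)$.
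\end{corollary}
\begin{proof}
Suppose the problem is $(r,R)$-hard. Apply Theorem~\ref{thm:attack} with $q=\lceil2nR\rceil$ and $\gamma=\frac16$. The number of answers read and the stream length are $q^{O(1)}$. Lemma~\ref{lem:pd} gives $O(S\log q)>\lfloor r\log q\rfloor$, so $r=O(S)$.

Hence for some $r=O(S)$, either $r\ge n$ or the problem is not $(r,R)$-hard. In the first case take $\bA=I_n$. In the second, take the rows of $\bA$ to span a subspace that admits no conflict.
\end{proof}

\section{Applications to Turnstile Lower Bounds}\label{sec:apps}
To apply the framework, we only need to find a conflict in the kernel of a known matrix. The kernel arguments below are standard for deterministic sketches~\cite{CDD09,Gan08,NNW14}.

\subsection{Norm Estimation}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r=n-1$ and $R=5B\sqrt n$. Given $V$, take a unit vector $u\perp V$, and set $v_0=0$ and $v_1=Ru$. If $\|x/L-v_0\|_\infty\le2$, then $\|x\|_2\le2L\sqrt n$. If $\|x/L-v_1\|_\infty\le2$, then $\|x\|_2\ge3BL\sqrt n$. So testing whether the answer exceeds $2BL\sqrt n$ gives a conflict. Now apply Theorem~\ref{thm:attack} with $q=n$, and Corollary~\ref{cor:pd}.
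\end{proof}

Any function that is within a factor $\poly(n)$ of $\|x\|_2$ inherits these bounds, by increasing $B$. This covers $L_p$ for every fixed $p\in(0,\infty]$. With $n=d^2$, it also covers the operator, Schatten, and Ky Fan norms of $d\times d$ matrices.

\subsection{Point Queries and Compressed Sensing}
In both problems the answer describes a vector $\hat x\in\R^n$. For \emph{$L_p$ point query}, we require $\|\hat x-x\|_\infty\le\eps\|x\|_p$. For \emph{$\ell_2/\ell_2$ recovery} with factor $B\ge1$, we require $\|\hat x-x\|_2\le B\|x-x'\|_2$ for every $1$-sparse $x'$. Recovery with larger sparsity is only harder.

\begin{corollary}\label{cor:apps}
For $L_p$ point query with $p\in[1,2]$ and $\eps\le\frac18$, let $r=\lfloor\min\{n/2,\,n^{2-2/p}/(64\eps^2)\}\rfloor$. For $\ell_2/\ell_2$ recovery, let $r=\lfloor n/(16B^2)\rfloor$. In both cases, algorithms that succeed with probability $\frac23$ against polynomial-time white-box adversaries need $\Omega(r\log n)$ bits. Pseudodeterministic algorithms need $\Omega(r)$ bits.
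\end{corollary}
\begin{proof}
For point query, set $B=1$. We may assume $r\ge1$, so that $B\le\sqrt n$. Let $\dim V=r$. Since $P_V$ has trace $r$, some coordinate $i$ satisfies $\|P_Ve_i\|_2^2=(P_V)_{ii}\le r/n$. The vector $u=e_i-P_Ve_i$ is orthogonal to $V$, and it has $\|u\|_2\le1$ and $u_i\ge\frac12$. The error permitted on input $u$ is at most $\frac14$, because in the two cases
\[\eps\|u\|_p\le\eps\big(1+n^{1/p-1/2}\sqrt{r/n}\big)\le\tfrac14\qquad\text{and}\qquad B\|u-e_i\|_2\le B\sqrt{r/n}\le\tfrac14.\]

Let $R=36Bn$, $v_0=0$, and $v_1=Ru$. A perturbation of $L_\infty$ norm at most $2$ changes the $i$-th coordinate by at most $2$, and the permitted error by at most $2Bn$. So a correct answer has $\hat x_i/L\le4Bn$ near $v_0$, and $\hat x_i/L\ge R/4-4Bn=5Bn$ near $v_1$. This is a conflict, and it is computable in polynomial time. Apply Theorem~\ref{thm:attack} with $q=n+1$, and Corollary~\ref{cor:pd}.
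\end{proof}

\section{Distinct Elements and Insertion-Only Streams}\label{sec:short}
In this section we prove Theorem~\ref{thm:short}. Like the lower bounds of~\cite{Gav25,GHR26}, we move gradually from one side of a gap problem to the other while preserving the answer. Those arguments restrict the input to exponentially small sets. Ours must use a process that can be sampled efficiently.

Let $\mathcal Y=[b]^s$, with uniform distribution $\mathcal U$. Let $Q$ be the symmetric Markov kernel that picks a uniform coordinate and gives it a uniform value. The \emph{free walk} takes a step of $Q$ at each ring of a rate-one Poisson clock. Its kernel at time $t$ is $\mathcal P_t=e^{t(Q-I)}$, which resamples each coordinate independently with probability $1-e^{-t/s}$.

\subsection{A Metropolis Walk with Decreasing Noise}
Fix $f:\mathcal Y\to[0,1]$, parameters $K,d>0$, and a time $T\ge2d$. Let $\lambda=d/T$, and define the potential
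\[\Phi_t=K\,\mathcal P_{d-\lambda t}f,\qquad 0\le t\le T.\]
The \emph{guided walk} for $f$ proposes steps as the free walk does. It accepts a proposed step from $y$ to $y'$ at time $t$ with probability $\min\{1,e^{\Phi_t(y')-\Phi_t(y)}\}$. Let $\mu_t$ be its law at time $t$, and let $\rej_t$ be the probability that a proposal at time $t$ is rejected. The expected number of rejections is $\int_0^T\rej_t\,dt$.

\begin{lemma}[Free energy lemma]\label{lem:energy}
For every function $f$ and every initial law $\mu_0$,
\[\KL(\mu_T\|\mathcal U)-K\,\E_{\mu_T}f+\frac d{2T}\int_0^T\rej_t^2\,dt\ \le\ \KL(\mu_0\|\mathcal U)-K\,\E_{\mu_0}\mathcal P_df.\]
\end{lemma}
\begin{proof}
Let $F(t)=\KL(\mu_t\|\mathcal U)-\E_{\mu_t}\Phi_t$. This function is continuous on $[0,T]$. It is differentiable for $t>0$, since $\mu_t$ then has full support. It suffices to show that $-F'(t)\ge\frac\lambda2\rej_t^2$.

Order each pair $\{y,y'\}$ of distinct points so that $\Delta=\Phi_t(y')-\Phi_t(y)\ge0$. Write $u=\mu_t(y)$, $v=\mu_t(y')$, and $w=ve^{-\Delta}$. The net flow of probability from $y$ to $y'$ is $Q(y,y')(u-w)$. Also $\partial_t\Phi_t=-\lambda(Q-I)\Phi_t$. Therefore
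\[-F'(t)=\sum_{\{y,y'\}}Q(y,y')\left[(u-w)\ln\frac uw+\lambda(v-u)\Delta\right].\]
The expression in brackets equals
\[(u-w)\left(\ln\frac uw-\lambda\Delta\right)+\lambda(v-w)\Delta.\]
Its first term is negative only if $w<u<we^{\lambda\Delta}$. In that case, convexity gives $u-w\le w(e^{\lambda\Delta}-1)\le\lambda w(e^\Delta-1)=\lambda(v-w)$, so the first term is at least $-\lambda^2(v-w)\Delta$. Since $\lambda\le\frac12$ and $\Delta\ge1-e^{-\Delta}$, the bracket is always at least
\[\lambda(1-\lambda)(v-w)\Delta\ \ge\ \tfrac\lambda2\,v\,(1-e^{-\Delta})^2.\]
Finally, $\rej_t=\sum_{\{y,y'\}}Q(y,y')\,v\,(1-e^{-\Delta})$, and the weights $Q(y,y')\,v$ sum to at most $1$. The Cauchy--Schwarz inequality gives $-F'(t)\ge\frac\lambda2\rej_t^2$.
\end{proof}

\subsection{Slow and Fast Sequences}
We now give the algorithm a sequence $Y_0,\ldots,Y_{k-1}\in\mathcal Y$. Each $Y_j$ is translated into at most $s$ updates by a fixed, efficiently computable rule, which may depend on $j$. Call the sequence \emph{slow} if the Hamming distances between consecutive terms sum to at most $100kd$. Call it \emph{fast} if all but at most $\theta s$ coordinates take $k$ distinct values.

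\begin{lemma}\label{lem:slowfast}
Let $k\ge2$, $\theta\in(0,\frac12]$, $b=\lceil200k^2/\theta\rceil$, $d\le s$, and $S\le d/b^4$. Suppose an efficient test accepts every correct answer on slow sequences, and rejects every correct answer on fast sequences. Then a copying adversary running in time $\poly(s,b)$ wins against every $S$-bit algorithm with probability at least $0.48$.
\end{lemma}
\begin{proof}
Let $\ell=k-1$, $T=s\ln b$, and $K=100\ell S$. Note that $T\ge2d$. Let $H_j$ be the state after $Y_j$.

In the \emph{honest process}, $Y_0\sim\mathcal U$ and $Y_j\sim\mathcal P_d(Y_{j-1},\cdot)$. Let $f_{j,h}(y)$ be the probability that the test accepts the final answer if $H_{j-1}=h$, $Y_j=y$, and the later terms are drawn honestly. In the \emph{guided process}, $Y_0\sim\mathcal U$, and $Y_j$ is the endpoint of the guided walk for $f_{j,H_{j-1}}$ started at $Y_{j-1}$. The adversary runs one of the two processes, chosen by a fair coin.

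\emph{The guided process preserves the answer.}
Let $a_j$ be the probability of acceptance when $Y_1,\ldots,Y_j$ are guided and the later terms are honest. With expectations over the guided process,
\[a_j=\E\,f_{j,H_{j-1}}(Y_j)\qquad\text{and}\qquad a_{j-1}=\E\,(\mathcal P_df_{j,H_{j-1}})(Y_{j-1}).\]
Let $D_j$ be the divergence of the law of $Y_j$ from $\mathcal U$ in the guided process, so that $D_0=0$. Given $H_{j-1}$, the average divergence of $Y_{j-1}$ from $\mathcal U$ is $D_{j-1}+I(Y_{j-1};H_{j-1})\le D_{j-1}+S$. The average divergence of $Y_j$ is at least $D_j$. Apply Lemma~\ref{lem:energy} conditionally on $H_{j-1}$, writing $\rej_{j,t}$ for the conditional rejection probability. Averaging gives
\[D_j-Ka_j+\frac d{2T}\,\E\int_0^T\rej_{j,t}^2\,dt\ \le\ D_{j-1}+S-Ka_{j-1}.\]
We sum over $j$ and use $D_\ell\ge0$ to obtain
\begin{equation}\label{eq:telescope}
K(a_0-a_\ell)+\frac d{2T}\sum_{j=1}^\ell\E\int_0^T\rej_{j,t}^2\,dt\ \le\ \ell S.
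\end{equation}
In particular, $a_\ell\ge a_0-0.01$.

\emph{The guided process is fast.}
Since $a_\ell-a_0\le1$, inequality~\eqref{eq:telescope} shows that the average of $\E\,\rej_{j,t}^2$ over $j$ and $t$ is at most $202S/d$. By the Cauchy--Schwarz inequality, the expected number of rejections is at most
\[15\,\ell T\sqrt{S/d}\le15\,ks\ln b/b^2\le ks/b.\]
The proposed coordinates and values are independent and uniform. A coordinate takes $k$ distinct values unless one of the following occurs:
\begin{itemize}
\item some proposal at this coordinate is rejected;
\item it receives no proposal in one of the $\ell$ walks, which has probability at most $\ell e^{-T/s}\le k/b$;
\item its initial value and its last proposed values in the $\ell$ walks are not all distinct, which has probability at most $k^2/(2b)$.
\end{itemize}
So the expected fraction of exceptional coordinates is at most $2k^2/b\le\theta/100$. By Markov's inequality, the guided sequence is fast with probability at least $0.99$. Likewise, the honest process takes $\ell d$ steps in expectation, so it is slow with probability at least $0.99$.

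\emph{The guided process can be sampled.}
Let $m_0=\lceil200\ell T\rceil$. The adversary gives up if there are more than $m_0$ proposals, which has probability at most $\frac1{200}$. Each value $\Phi_t(y)/K$ is the mean of a bit that the adversary can sample: draw a point from $\mathcal P_{d-\lambda t}(y,\cdot)$, give it to a copy, continue honestly, and apply the test.

For each proposal, the adversary estimates both values of the potential from $(200Km_0)^2$ fresh samples each. The map $z\mapsto\min\{1,e^z\}$ is $1$-Lipschitz, so this changes the probability of accepting the step by at most $\frac1{200m_0}$. Coupling step by step, the sampled process is within total variation distance $0.01$ of the guided process. The running time is $\poly(s,b)$.

\emph{Conclusion.}
On the honest branch, the algorithm errs with probability at least $1-a_0-0.01$. On the guided branch, it errs with probability at least $a_0-0.03$. The average is $0.48$.
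\end{proof}

\subsection{Putting It All Together}
\begin{proof}[Proof of Theorem~\ref{thm:short}]
Let $s=\lfloor n/b\rfloor$, and identify $[s]\times[b]$ with a subset of $[n]$. A point $y\in\mathcal Y$ represents the set $\{(i,y_i):i\in[s]\}$. Each stream below has length $ks\le n$, and each test compares the answer with a threshold.

For $L_0$, take $k=2$, $\theta=\frac12$, and $d=s/(500\alpha)$, so that $b=1600$. Insert the set $Y_0$ and delete the set $Y_1$. A slow sequence has $L_0\le400d<s/\alpha$, and a fast sequence has $L_0\ge s$. Lemma~\ref{lem:slowfast} applies whenever $S\le d/b^4=\Omega(n/\alpha)$.

For $F_p$, let $k=1+\lceil(4\alpha)^{1/|p-1|}\rceil$ and $d=s/(200k)$, and insert all $k$ sets. A slow sequence has at most $s/2$ changes. So at least $s/2$ items have frequency $k$, and at most $2s$ items appear.
\begin{itemize}
\item If $p>1$, take $\theta=k^{-p}$. A slow sequence has $F_p\ge k^ps/2$. A fast sequence has $F_p\le ks+\theta sk^p\le2ks$.
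\item If $p<1$, take $\theta=\frac12$. A slow sequence has $F_p\le2k^ps$. A fast sequence has $F_p\ge ks/2$.
\end{itemize}
In both cases the two values differ by a factor of at least $k^{|p-1|}/4>\alpha$. Lemma~\ref{lem:slowfast} applies whenever $S\le d/b^4$. Since $k$ and $b$ are $\alpha^{O_p(1)}$, this holds if $1\le S\le n/\alpha^{C_p}$ for a large enough $C_p$.

Both attacks read $\poly(n)$ answers, so Lemma~\ref{lem:pd} gives the pseudodeterministic bounds.
\end{proof}

\end{document}
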